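\documentclass[oneside,british]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\usepackage{babel}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\begin{document}

\title[Exponentially separated self-conformal measures]
{A short proof of the dimension formula for exponentially separated
self-conformal measures on $\mathbb{R}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A80, 37C45}
\keywords{self-conformal measure, exponential separation, entropy,
Sperner's theorem}

\begin{abstract}
Rapaport proved that $\dim\mu=\min\{1,H(p)/\chi\}$ for every self-conformal
measure $\mu$ of an exponentially separated real analytic iterated function
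system on an interval with no common fixed point. We give a short and
elementary proof, which needs only that the maps be $C^{\infty}$.

When $\dim\mu<H(p)/\chi$, a pigeonhole argument produces many pairs of
equally likely words whose maps differ by a small amount of constant sign.
Exchanging such words in many places expresses $\mu$ as an average of images
of discrete cubes, mostly under monotone maps, and Sperner's theorem then
gives $\dim\mu=1$. No inverse theorem for entropy is used.
\end{abstract}

\maketitle

\section{Introduction and the main result}

\subsection{Background}

By an iterated function system (IFS) on $I:=[0,1]$ we mean a finite nonempty
family $\Phi=\{\varphi_{i}\}_{i\in\Lambda}$ of $C^{2}$ maps $I\to I$ with
$0<|\varphi_{i}'|<1$ on $I$. Fix a positive probability vector
$p=(p_{i})_{i\in\Lambda}$. Hutchinson \cite{Hut} showed that the equations
\[
K=\bigcup_{i\in\Lambda}\varphi_{i}(K)\quad\text{and}\quad
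\mu=\sum_{i\in\Lambda}p_{i}\cdot\mu\circ\varphi_{i}^{-1}
\]
determine a nonempty compact set $K\subset I$, the attractor, and a Borel
probability measure $\mu$ on $K$, the self-conformal measure. Feng and Hu
\cite[Theorem 2.8]{FH} proved that $\mu$ is exact dimensional: as
$r\downarrow0$, the ratio $\log\mu([x-r,x+r])/\log r$ converges for
$\mu$-a.e.\ $x$ to a constant $\dim\mu$.

The expected value of this constant is
\begin{equation}
\dim\mu=\min\{1,H(p)/\chi\},\label{eq:formula}
\end{equation}
where the entropy and the Lyapunov exponent are given by
\[
H(p):=-\sum_{i\in\Lambda}p_{i}\log p_{i}\quad\text{and}\quad
\chi:=-\sum_{i\in\Lambda}p_{i}\int\log|\varphi_{i}'|\,d\mu.
\]
The formula can fail when two different compositions of the maps coincide,
so some separation has to be assumed. Write
$\varphi_{u}:=\varphi_{i_{1}}\circ\dots\circ\varphi_{i_{n}}$ for
$u=i_{1}\dots i_{n}\in\Lambda^{n}$, and write $\Vert\cdot\Vert$ for the
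supremum norm on $I$.

\begin{defn}\label{def:sep}
The IFS $\Phi$ is \emph{exponentially separated} if, for some $c>0$, there
are infinitely many $n$ such that $\Vert\varphi_{u}-\varphi_{v}\Vert\ge c^{n}$
whenever $u,v\in\Lambda^{n}$ are distinct.
\end{defn}

Hochman \cite{Ho} proved (\ref{eq:formula}) for exponentially separated
systems of similarities, by means of his inverse theorem for the entropy of
convolutions. Hochman and Solomyak \cite{HS} treated M\"obius maps. Rapaport
\cite{Ra} then proved the formula for real analytic maps, which need not lie
in any finite-dimensional group. His proof reduces the problem to an entropy
increase theorem for measures on spaces of polynomials, and derives that
theorem from the inverse theorem. Z.~Feng and Rapaport \cite{FR} follow the
same route for holomorphic systems in the plane.

For similarities, other methods are now available. Kittle and Kogler
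\cite{KK1} reproved and extended Hochman's theorem without the inverse
theorem, using the variance summation method of Kittle \cite{Ki}. Recently,
OpenAI \cite{OAI} and Kittle and Kogler \cite{KK2} showed that, for
similarities of the line, exponential separation can be replaced by the
absence of exact overlaps. For analytic maps, we know of no proof other than
that of \cite{Ra}.

\subsection{The main result}

We give a short proof of the following theorem. For real analytic maps it is
the main theorem of \cite{Ra}.

\begin{thm}\label{thm:main}
Let $\Phi=\{\varphi_{i}\}_{i\in\Lambda}$ be a finite family of $C^{\infty}$
maps $I\to I$ with $0<|\varphi_{i}'|<1$ on $I$. Assume that $\Phi$ is
exponentially separated and that its maps have no common fixed point. Then,
for every positive probability vector $p$, the self-conformal measure $\mu$
satisfies $\dim\mu=\min\{1,H(p)/\chi\}$.
\end{thm}

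The $C^{\infty}$ case is not covered by \cite{Ra} and appears to be new. It
requires no extra work. The following example, which is not used later,
shows that no finite degree of smoothness would suffice.

\begin{rem*}
Fix $k\ge2$, a small $\gamma>0$, and a smooth function $b$ with compact
support in $(0,1)$ which equals $1$ on $[1/4,3/4]$. Let $h$ vanish on the
middle-third Cantor set, and on each gap $(x,x+l)$ of that set let
$h(x+ly):=\gamma l^{k+1}b(y)$. Then $h\in C^{k}(I)$, and $h'=0$ on the Cantor
set. Take
\[
\varphi_{0}(x)=x/3,\qquad\varphi_{1}(x)=(x+2)/3,\qquad
\varphi_{2}(x)=(x+h(x))/3.
\]
For $u\in\{0,1,2\}^{n}$, the point $\varphi_{u}(1/2)$ lies in a gap of length
$3^{-n-1}$, and this gap determines where the letter $1$ occurs in $u$. The
relative position of the point in the gap is $1/2+\gamma\sum3^{-jk}$, summed
over those $j$ for which the $j$th letter of $u$ from the right is $2$. Thus
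distinct words give points at least $\gamma3^{-kn-n-1}$ apart, and the system
is exponentially separated. For uniform $p$ we have $H(p)/\chi=1$, although
$\mu$ is carried by the Cantor set.
\end{rem*}

\subsection{About the proof and structure of the paper}

We assume that $\dim\mu<H(p)/\chi$ and show that $\dim\mu=1$. There are two
steps.

First, we match a definite proportion of the words of some large length into
pairs $\{u,v\}$ of equal probability. For each pair, $\varphi_{u}-\varphi_{v}$
has constant sign and size about $s$, where $s$ is common to all pairs and is
much smaller than the typical contraction ratio. The pairs come from a maximal
matching at a scale chosen by the pigeonhole principle.

Second, we place $4^{m}$ such matchings along a random infinite word, at
positions where an exchange moves the coded point by about a prescribed
amount $2^{-t}$. The coded point is then a monotone function of the choices
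of whether to exchange. By Sperner's theorem, it falls in any interval of
length $2^{-t}$ with probability $O(2^{-m})$. Its standard deviation is
$O(2^{m-t})$. Hence $\mu$ has entropy $m-O(1)$ between the scales $2^{m-t}$
and $2^{-t}$ for all large $t$, which forces $\dim\mu=1$.

Several of these ideas come from earlier work. Turning a dimension drop into
entropy between two exponential scales is due to Hochman \cite{Ho}. Lemma
\ref{lem:interp} is a form of Rapaport's finite-dimensional reduction: both
fixing a long suffix and evaluating at finitely many points are taken from
\cite{Ra}. The plan of using stopping times to add up, at one scale,
fluctuations from blocks of very different lengths is that of variance
summation \cite{Ki,KK1,KK2}. Varj\'u \cite{Va} extracted two-point measures
from entropy between scales. Anti-concentration via Sperner's theorem goes
back to Erd\H{o}s \cite{Er}, and Bourgain \cite{Bo} used it for nonlinear
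monotone functions in the study of a Furstenberg measure. A short proof of
Hochman's theorem is also announced among the supplements to \cite{KK2}. We
have not compared our argument with that supplement or with the text of
\cite{OAI}, and we claim no novelty in the self-similar case.

Our contribution is to arrange the fluctuations as monotone exchanges of
words. Monotonicity survives composition with nonlinear maps, so we never
have to approximate anything by a convolution. This removes the need for the
inverse theorem, uniform entropy dimension, linearisation of entropy and
fibre measures used in \cite{Ra}, and for the Lie group and Gaussian
approximation used in \cite{KK1}. Beyond calculus and basic probability and
entropy, we use only exact dimensionality in the form (\ref{eq:entdim}), the
ergodic theorem and Sperner's theorem.

Section \ref{sec:prelim} collects standard estimates. The two steps are
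carried out in Sections \ref{sec:exchange} and \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The setup}

From now on $\Phi$, $p$ and $\mu$ are as in Theorem \ref{thm:main}, and $c$
is as in Definition \ref{def:sep}. Fix $0<a\le\rho<1$ with
$a\le|\varphi_{i}'|\le\rho$ on $I$ for all $i$. Logarithms are to base $2$,
and $|\cdot|$ is the maximum norm on $\mathbb{R}^{k}$. Constants implied by
$O(\cdot)$ depend only on $\Phi$, $p$ and any subscripts shown.

Let $\Lambda^{*}$ be the set of finite words, including the empty word, whose
map is the identity. Since there is no common fixed point, $K$ has at least
two points. Applying the injective maps $\varphi_{u}$ to them gives
arbitrarily close pairs of distinct points of $K$. Thus $K$ is infinite.

\subsection{Bounded distortion}

\begin{lem}\label{lem:dist}
There are constants $C,C_{1},C_{2},\dots$ such that for all $u\in\Lambda^{*}$,
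\begin{enumerate}
\item $\left|\log\left(\varphi_{u}'(x)/\varphi_{u}'(y)\right)\right|\le C|x-y|$
for $x,y\in I$;
\item $\Vert\varphi_{u}^{(k)}\Vert\le C_{k}$ for $k\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C_{0}$ be a common Lipschitz constant of the functions
$\log|\varphi_{i}'|$. By the chain rule, $\log|\varphi_{u}'|$ has Lipschitz
constant at most $C_{0}\sum_{j\ge0}\rho^{j}$. This gives (1).

For (2), take $C_{1}=1$ and use induction on $k$. For $k\ge2$, the $k$th
derivative of $\varphi_{i}\circ\varphi_{u}$ equals
$(\varphi_{i}'\circ\varphi_{u})\varphi_{u}^{(k)}$ plus a fixed polynomial in
the functions $\varphi_{i}^{(j)}\circ\varphi_{u}$ with $2\le j\le k$ and
$\varphi_{u}^{(j)}$ with $1\le j<k$. Hence
$\Vert\varphi_{iu}^{(k)}\Vert\le\rho\Vert\varphi_{u}^{(k)}\Vert+O_{k}(1)$,
and iterating this bound proves (2).
\end{proof}

Set $r_{u}:=\min_{I}|\varphi_{u}'|$. For $u,v\in\Lambda^{*}$ we then have
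\begin{equation}
r_{uv}\ge r_{u}r_{v}\quad\text{and}\quad
r_{u}\le|\varphi_{u}'|\le2^{C}r_{u}\text{ on }I.\label{eq:ru}
\end{equation}

\subsection{Symbolic notations}

Let $\omega=\omega_{1}\omega_{2}\dots$ be a sequence of independent random
letters with law $p$. Its prefix $\omega|_{n}$ of length $n$ equals
$u=i_{1}\dots i_{n}$ with probability $p_{u}:=p_{i_{1}}\cdots p_{i_{n}}$. The
point
\[
X:=\Pi(\omega):=\lim_{n\to\infty}\varphi_{\omega|_{n}}(0)
\]
has law $\mu$ and lies in $\varphi_{\omega|_{n}}(I)$ for every $n$. The
function $-\log|\varphi_{\omega_{1}}'(\Pi(\omega_{2}\omega_{3}\dots))|$ has
mean $\chi$. So the ergodic theorem, the chain rule and (\ref{eq:ru}) give
\begin{equation}
-\frac{1}{n}\log r_{\omega|_{n}}\longrightarrow\chi
\quad\text{almost surely.}\label{eq:lln}
\end{equation}

\subsection{Entropy}

We write $H(\cdot)$ and $H(\cdot\mid\cdot)$ for the Shannon entropy and
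conditional entropy of random variables. For $z\in\mathbb{R}^{k}$ and
$t\in\mathbb{Z}$, let $[z]_{t}:=\lfloor2^{t}z\rfloor$, with the integer part
taken in each coordinate. Note that $[z]_{t+1}$ determines $[z]_{t}$. Since
$\mu$ is exact dimensional, its entropy dimension equals $\dim\mu$ (see
\cite{Yo}), meaning that
\begin{equation}
\lim_{t\to\infty}\frac{1}{t}H([X]_{t})=\dim\mu.\label{eq:entdim}
\end{equation}

\begin{lem}\label{lem:close}
For bounded real random variables $Y,Z$ and $t\in\mathbb{Z}$,
\[
H([Y]_{t})\le H([Z]_{t})+2\,\mathbb{E}\log\left(1+2^{t}|Y-Z|\right)+4.
\]
\end{lem}

\begin{proof}
Set $D:=[Y]_{t}-[Z]_{t}$, so that $H([Y]_{t}\mid[Z]_{t})\le H(D)$. As
$\sum_{j\in\mathbb{Z}}(1+|j|)^{-2}<4$, Gibbs' inequality gives
$H(D)\le2+2\,\mathbb{E}\log(1+|D|)$. Since $1+|D|\le2(1+2^{t}|Y-Z|)$, we get
\begin{equation}
H([Y]_{t}\mid[Z]_{t})\le2\,\mathbb{E}\log\left(1+2^{t}|Y-Z|\right)+4,
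\label{eq:close}
\end{equation}
which implies the lemma.
\end{proof}

Fix $x\in I$ and $\delta\ge0$. We have
$|X-\varphi_{\omega|_{n}}(x)|\le2^{C}r_{\omega|_{n}}$. Therefore, by
(\ref{eq:lln}) and bounded convergence,
\begin{equation}
\mathbb{E}\log\left(1+2^{t}|X-\varphi_{\omega|_{n}}(x)|\right)
\le\delta n+o(n)\quad\text{for }t=\lceil(\chi+\delta)n\rceil.
\label{eq:coarse}
\end{equation}
With $\delta=0$, Lemma \ref{lem:close} now gives
$H([X]_{\lceil\chi n\rceil})\le H(\omega|_{n})+o(n)=nH(p)+o(n)$. Also
$H([X]_{t})\le t+1$ for $t\ge0$. By (\ref{eq:entdim}), this proves the
familiar upper bound
\begin{equation}
\dim\mu\le\min\{1,H(p)/\chi\}.\label{eq:upper}
\end{equation}

\section{A word exchange result}\label{sec:exchange}

In this section we show that a dimension drop forces many words to have a
nearby partner.

\begin{prop}\label{prop:exchange}
Suppose that $\dim\mu<H(p)/\chi$. Then there are $A>1$ and $q>0$ with the
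following property. For every $0<\eta<1$ there exist $0<s<\eta$, an integer
$N\ge1$ and a permutation $\tau$ of $\Lambda^{N}$, with $p_{\tau u}=p_{u}$
for all $u$, such that
\begin{enumerate}
\item whenever $\tau u\ne u$, we have
$s\le|\varphi_{\tau u}-\varphi_{u}|\le As$ and
$|\varphi_{\tau u}'-\varphi_{u}'|\le As$ on $I$;
\item $\mathbb{P}\{\tau(\omega|_{N})\ne\omega|_{N}\}\ge q$;
\item $\mathbb{P}\{r_{\omega|_{N}}<s/\eta\}<\eta$.
\end{enumerate}
\end{prop}

\subsection{Interpolation}

The next lemma shows that the difference of two maps whose words share a long
suffix is controlled by its values at a fixed finite set of points. It is the
only place where we use exponential separation, smoothness beyond $C^{2}$, or
the absence of a common fixed point.

\begin{lem}\label{lem:interp}
For each $0<\theta<1$ there are $x_{1},\dots,x_{k}\in K$ and $L>1$ such that
the following holds for infinitely many $n$. If $u,v\in\Lambda^{n}$ are
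distinct and have the same last $\lceil\theta n\rceil$ letters, then
$g:=\varphi_{u}-\varphi_{v}$ satisfies
\[
c^{n}\le\Vert g\Vert+\Vert g'\Vert\le L\max_{1\le j\le k}|g(x_{j})|.
\]
\end{lem}

\begin{proof}
Choose $k\ge1$ with $\rho^{\theta k}<c$, and any distinct
$x_{1},\dots,x_{k}\in K$. Let $n$ be large and as in Definition
\ref{def:sep}, so that $\Vert g\Vert\ge c^{n}$.

Write $u=\tilde{u}w$ and $v=\tilde{v}w$ with $w$ of length
$\lceil\theta n\rceil$, and let $S$ be an affine bijection from $I$ onto
$\varphi_{w}(I)$. Then $g=h\circ\psi$, where
\[
h:=(\varphi_{\tilde{u}}-\varphi_{\tilde{v}})\circ S\quad\text{and}\quad
\psi:=S^{-1}\circ\varphi_{w}.
\]
Since $\psi(I)=I$ and $|S'|\le\rho^{\theta n}$, Lemma \ref{lem:dist} gives
\[
2^{-C}\le|\psi'|\le2^{C}\quad\text{and}\quad
\Vert h^{(k)}\Vert\le2C_{k}\rho^{\theta kn}.
\]

Let $P$ be the polynomial of degree less than $k$ which agrees with $h$ at
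the $k$ nodes $\psi(x_{j})$, and set $d:=\max_{j}|g(x_{j})|$. The nodes are at
least $2^{-C}\min_{i\ne j}|x_{i}-x_{j}|$ apart, so Lagrange's formula gives
$\Vert P\Vert+\Vert P'\Vert=O_{\theta}(d)$. By Rolle's theorem, $(h-P)^{(j)}$
has a zero in $I$ for each $0\le j<k$. Hence
\[
\Vert h-P\Vert\le\Vert(h-P)'\Vert\le\dots\le\Vert(h-P)^{(k)}\Vert
=\Vert h^{(k)}\Vert.
\]
It follows that
\[
\Vert g\Vert+\Vert g'\Vert\le2^{C}\left(\Vert h\Vert+\Vert h'\Vert\right)
\le O_{\theta}(d)+O_{\theta}(\rho^{\theta kn}).
\]
For large $n$ the last term is at most $c^{n}/2\le\Vert g\Vert/2$, so it can
be absorbed into the left-hand side.
\end{proof}

\subsection{Proof of the word exchange result}

\begin{proof}[Proof of Proposition \ref{prop:exchange}]
Set $\Delta:=H(p)-\chi\dim\mu>0$ and $\theta:=\Delta/(4H(p))$, and let
$x_{1},\dots,x_{k}$ and $L$ be given by Lemma \ref{lem:interp}. Set
$\delta:=\Delta/(8k+4)$, and fix positive integers $M,m,b$ with
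\[
2^{-M}<c,\qquad\frac{\Delta m}{6M}\ge k+2,\qquad L\rho^{b}\le\frac{1}{2}.
\]
None of these depends on $\eta$. Let $n$ be as in Lemma \ref{lem:interp},
and large in terms of these constants and $\eta$. For $u\in\Lambda^{n}$ put
\[
V(u):=\left(\varphi_{u}(x_{1}),\dots,\varphi_{u}(x_{k})\right),\qquad
T(u):=\left(p_{u},\text{ the last }\lceil\theta n\rceil
\text{ letters of }u\right).
\]
Write $U:=\omega|_{n}$, $V:=V(U)$ and $T:=T(U)$.

\medskip\noindent\emph{Choosing a scale.}
As $p_{U}$ takes at most $(n+1)^{|\Lambda|}$ values, we have
$H(T)\le\Delta n/4+o(n)$. Let $t_{0}:=\lceil(\chi+\delta)n\rceil$. Applying
(\ref{eq:close}) and (\ref{eq:coarse}) to each coordinate of $V$, and then
(\ref{eq:entdim}), we get
\[
H([V]_{t_{0}})\le H([X]_{t_{0}})+2k\delta n+o(n)
\le n\chi\dim\mu+\Delta n/4+o(n).
\]
Since $H(U)=nH(p)$ and $n$ is large, it follows that
\[
H(U\mid T,[V]_{t_{0}})\ge\Delta n/3.
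\]

By Lemma \ref{lem:interp}, distinct words $u,v$ with $T(u)=T(v)$ satisfy
$|V(u)-V(v)|\ge c^{n}/L>2^{-Mn}$. So, with $l:=\lceil Mn/m\rceil\le2Mn/m$,
the pair $(T,[V]_{t_{0}+lm})$ determines $U$. By the chain rule for entropy,
\[
\sum_{i=0}^{l-1}H\left([V]_{t_{0}+(i+1)m}\mid T,[V]_{t_{0}+im}\right)
=H(U\mid T,[V]_{t_{0}})\ge\Delta n/3.
\]
Hence there is an integer $t\ge t_{0}$ with
\begin{equation}
H([V]_{t+m}\mid T,[V]_{t})\ge\frac{\Delta m}{6M}\ge k+2.\label{eq:scale}
\end{equation}

\medskip\noindent\emph{Matching the words.}
Choose a maximal family of disjoint pairs $\{u,v\}\subset\Lambda^{n}$
satisfying
\[
T(u)=T(v)\quad\text{and}\quad2^{-t-m}\le|V(u)-V(v)|\le2^{-t},
\]
and let $G$ be the union of these pairs. If $u,v\notin G$ have the same values
of $T$ and $[V]_{t}$, then $|V(u)-V(v)|<2^{-t-m}$ by maximality. Thus, once
$T$ and $[V]_{t}$ are known, $[V]_{t+m}$ has at most $2^{k}$ possible values
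on the event $\{U\notin G\}$. On the event $\{U\in G\}$ it has at most
$2^{km}$. Revealing which event occurs costs at most one bit, so
\[
H([V]_{t+m}\mid T,[V]_{t})\le1+k+km\,\mathbb{P}\{U\in G\}.
\]
Comparing with (\ref{eq:scale}), we obtain $\mathbb{P}\{U\in G\}\ge1/(km)$.

\medskip\noindent\emph{Defining the permutation.}
Let $\{u,v\}$ be one of the chosen pairs, and set $g:=\varphi_{u}-\varphi_{v}$
and $d:=|V(u)-V(v)|$. Pick $j$ with $|g(x_{j})|=d$. Since $x_{j}\in K$, we can
pick $z\in\Lambda^{b}$ with $x_{j}\in\varphi_{z}(I)$. This interval has length
at most $\rho^{b}\le1/(2L)$, and $\Vert g\Vert+\Vert g'\Vert\le Ld$ by Lemma
\ref{lem:interp}. Therefore $\varphi_{uz}-\varphi_{vz}=g\circ\varphi_{z}$
satisfies
\[
d/2\le|\varphi_{uz}-\varphi_{vz}|\le Ld\quad\text{and}\quad
|\varphi_{uz}'-\varphi_{vz}'|\le Ld\quad\text{on }I.
\]

Set $N:=n+b$. Let $\tau$ exchange $uz$ and $vz$ for each chosen pair, with
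$z$ the word picked for that pair, and let it fix all other words in
$\Lambda^{N}$. As $T(u)=T(v)$, we have $p_{uz}=p_{vz}$. Properties (1) and
(2) hold with
\[
s:=2^{-t-m-1},\qquad A:=2^{m+1}L,\qquad q:=\frac{(\min_{i}p_{i})^{b}}{km}.
\]
Finally, $s\le2^{-(\chi+\delta)n}$. So for large $n$ we have $s<\eta$, and
(3) follows from (\ref{eq:lln}).
\end{proof}

\section{Proof of the main result}\label{sec:main}

Sperner's theorem \cite{Sp} states that a subset of $\{0,1\}^{d}$ in which no
two elements are comparable in the coordinatewise order has at most
$\binom{d}{\lfloor d/2\rfloor}$ elements. This number is at most
$2^{d}/\sqrt{d}$. We use the theorem through the following lemma.

\begin{lem}\label{lem:cube}
Let $B\ge1$, and let $t,m,d$ be positive integers with $4^{m}/B\le d\le4^{m}$.
Let $F:\{0,1\}^{d}\to\mathbb{R}$. Suppose that changing the $j$th coordinate
from $0$ to $1$ always changes $F$ by an amount whose sign depends only on
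$j$, and whose absolute value lies in $[2^{-t},B2^{-t}]$. Then, for the
uniform measure on $\{0,1\}^{d}$,
\[
H([F]_{t}\mid[F]_{t-m})\ge m-O_{B}(1).
\]
\end{lem}

\begin{proof}
After reflecting some coordinates, we may assume that all the signs are
positive. The values of $F$ at two distinct comparable points then differ by
at least $2^{-t}$. By Sperner's theorem, each value of $[F]_{t}$ has
probability at most $1/\sqrt{d}$. Thus
\[
H([F]_{t})\ge\tfrac{1}{2}\log d\ge m-\tfrac{1}{2}\log B.
\]
Revealing the coordinates one at a time expresses $F-\mathbb{E}F$ as a sum of
$d$ martingale differences, each bounded by $B2^{-t}$. These are orthogonal,
so $\mathbb{E}|F-\mathbb{E}F|\le\sqrt{d}\,B2^{-t}\le B2^{m-t}$. Lemma
\ref{lem:close} with $Z=\mathbb{E}F$, together with Jensen's inequality,
gives
\[
H([F]_{t-m})\le2\log(1+B)+4.
\]
Subtracting the two estimates proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
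By (\ref{eq:upper}), it suffices to assume that $\dim\mu<H(p)/\chi$ and to
prove that $\dim\mu\ge1$. Let $A$ and $q$ be as in Proposition
\ref{prop:exchange}. Let $m$ be a large integer, and set $\ell:=4^{m}$ and
$s_{\ell+1}:=\ell^{-2}$. For $j=\ell,\ell-1,\dots,1$ in turn, apply the
proposition with $\eta=s_{j+1}$ to obtain $s_{j}$, $N_{j}$ and $\tau_{j}$.
Thus $s_{1}<\dots<s_{\ell+1}=\ell^{-2}$. Let $t$ be any integer so large that
\[
R:=2^{1-t}/a<s_{1}.
\]
The implied constants below do not depend on $m$ or $t$.

\medskip\noindent\emph{Constructing the cube.}
Cut the random sequence $\omega$ into pieces,
\[
\omega=w_{1}u_{1}w_{2}u_{2}\dots w_{\ell}u_{\ell}\,\omega',
\]
as follows. Given the earlier pieces, $w_{j}$ is the shortest, possibly
empty, continuation for which the prefix
$v_{j}:=w_{1}u_{1}\dots u_{j-1}w_{j}$ satisfies $r_{v_{j}}\le R/s_{j}$. The
word $u_{j}$ consists of the next $N_{j}$ letters. The length of $v_{j}$ is a
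bounded stopping time. Hence $u_{1},\dots,u_{\ell}$ are independent, and
$u_{j}$ has the law of $\omega|_{N_{j}}$.

For $\epsilon\in\{0,1\}^{\ell}$, let $\omega^{\epsilon}$ be obtained from
$\omega$ by replacing $u_{j}$ with $\tau_{j}u_{j}$ whenever $\epsilon_{j}=1$,
keeping all the other pieces. Set
\[
F_{\omega}(\epsilon):=\Pi(\omega^{\epsilon}).
\]
For fixed $\epsilon$ the map $\omega\mapsto\omega^{\epsilon}$ is injective:
reading $\omega^{\epsilon}$ from the left, we recover $w_{1}$, then $u_{1}$,
then $w_{2}$, and so on. The possible prefixes $v_{\ell}u_{\ell}$ partition
$\Lambda^{\mathbb{N}}$ into finitely many cylinders. On each cylinder, the map
replaces the prefix by one of equal probability and keeps $\omega'$. It
therefore preserves the law of $\omega$. Consequently, if $\epsilon$ is
uniform and independent of $\omega$, then $F_{\omega}(\epsilon)$ has law
$\mu$. Since conditioning on $\omega$ cannot increase entropy,
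\begin{equation}
H([X]_{t}\mid[X]_{t-m})\ge
\mathbb{E}\,H\left([F_{\omega}]_{t}\mid[F_{\omega}]_{t-m}\right).
\label{eq:concave}
\end{equation}
On the right, the entropy is taken over $\epsilon$ and the expectation over
$\omega$.

Set $J:=\{j:\tau_{j}u_{j}\ne u_{j}\}$, and let $E$ be the event that
\[
|J|\ge q\ell/2\quad\text{and}\quad
r_{u_{j}}\ge s_{j}/s_{j+1}\text{ for all }1\le j\le\ell.
\]
By Proposition \ref{prop:exchange}(2) and Chebyshev's inequality, the first
condition fails with probability at most $1/(q^{2}\ell)$. By Proposition
\ref{prop:exchange}(3), the second fails with probability at most
$\ell\cdot\ell^{-2}$. Thus $\mathbb{P}(E)\ge1-O(4^{-m})$. Fix $\omega\in E$.
The function $F_{\omega}$ depends only on the coordinates in $J$, and we show
that Lemma \ref{lem:cube} applies to it.

\medskip\noindent\emph{Derivatives of the prefixes.}
First,
\begin{equation}
aR/s_{j}\le r_{v_{j}}\le R/s_{j}\quad\text{for }1\le j\le\ell.
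\label{eq:stop}
\end{equation}
The upper bound holds by definition. If $w_{j}$ is nonempty, which is the
case for $j=1$, the lower bound follows from the minimality of $w_{j}$ and
(\ref{eq:ru}). If $w_{j}$ is empty, it follows by induction, since then
$r_{v_{j}}\ge r_{v_{j-1}}r_{u_{j-1}}\ge(aR/s_{j-1})(s_{j-1}/s_{j})$.

Next we check that the exchanges hardly affect these derivatives. Write
$f_{j}:=\varphi_{v_{j}}$, and let $f_{j}^{\epsilon}$ be the map of the prefix
of $\omega^{\epsilon}$ with the same length as $v_{j}$. It depends only on
$\epsilon_{1},\dots,\epsilon_{j-1}$. Fix $\epsilon$ and set
$Q_{j}:=(f_{j}^{\epsilon})'/f_{j}'$, so that $Q_{1}=1$. Let $j<\ell$, and let
$z\in\{u_{j},\tau_{j}u_{j}\}$ be the word which stands in place of $u_{j}$ in
$\omega^{\epsilon}$. For $x\in I$ and $y:=\varphi_{w_{j+1}}(x)$, the chain
rule gives
\[
Q_{j+1}(x)=Q_{j}(\varphi_{z}(y))\cdot
\frac{f_{j}'(\varphi_{z}(y))}{f_{j}'(\varphi_{u_{j}}(y))}\cdot
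\frac{\varphi_{z}'(y)}{\varphi_{u_{j}}'(y)}.
\]
By Proposition \ref{prop:exchange}(1),
$|\varphi_{z}(y)-\varphi_{u_{j}}(y)|\le As_{j}\le A\ell^{-2}$, so the second
factor is $1+O(\ell^{-2})$ by Lemma \ref{lem:dist}(1). The third factor
differs from $1$ by at most $As_{j}/r_{u_{j}}\le As_{j+1}\le A\ell^{-2}$.
There are fewer than $\ell$ steps, so $Q_{j}=1+O(\ell^{-1})$ uniformly. As $m$
is large, $1/2\le Q_{j}\le2$ on $I$ for all $j$. Together with (\ref{eq:ru})
and (\ref{eq:stop}), this shows that $(f_{j}^{\epsilon})'$ has the sign of
$f_{j}'$ and that
\begin{equation}
\frac{2^{-t}}{s_{j}}\le|(f_{j}^{\epsilon})'|\le
\frac{2^{C+2}}{a}\cdot\frac{2^{-t}}{s_{j}}\quad\text{on }I.\label{eq:der}
\end{equation}

\medskip\noindent\emph{Conclusion.}
Let $j\in J$. Changing $\epsilon_{j}$ from $0$ to $1$ changes $F_{\omega}$ by
\[
f_{j}^{\epsilon}\left(\varphi_{\tau_{j}u_{j}}(x)\right)
-f_{j}^{\epsilon}\left(\varphi_{u_{j}}(x)\right),
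\]
where $x\in I$ is the point coded by the rest of $\omega^{\epsilon}$. The
continuous function $\varphi_{\tau_{j}u_{j}}-\varphi_{u_{j}}$ has absolute
value in $[s_{j},As_{j}]$ on $I$, and so has constant sign. By (\ref{eq:der})
and the mean value theorem, the change in $F_{\omega}$ has a sign which does
not depend on the other coordinates, and its absolute value lies in
$[2^{-t},B2^{-t}]$, where
\[
B:=\max\{2^{C+2}A/a,\,2/q\}.
\]
Moreover, $4^{m}/B\le|J|\le4^{m}$. So Lemma \ref{lem:cube} applies with
$d=|J|$ for every $\omega\in E$, and (\ref{eq:concave}) yields
\[
H([X]_{t})-H([X]_{t-m})\ge\mathbb{P}(E)\,(m-O(1))\ge m-O(1).
\]
This holds for all sufficiently large $t$. Summing over multiples of $m$ and
using (\ref{eq:entdim}), we get $\dim\mu\ge1-O(1/m)$. Letting $m\to\infty$
proves the theorem.
\end{proof}

\end{document}
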